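\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title{A centralizer theorem for free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Bergman's conjugation lemma for Malcev--Neumann series, we prove that the commutant in a free group factor of any nonscalar self-adjoint element of the group algebra is abelian, maximal amenable, and generated by the algebraic centralizer. The same holds for polynomials in free semicircular variables.
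\end{abstract}

\maketitle

\section{Introduction and the main result}

\noindent Let $F$ be the free group on a finite set $X$ with $|X|\geq 2$. We consider two dense $*$-subalgebras $R$ of a free group factor $\cM$:
\begin{itemize}
\item[(G)] $R=\CC F$ is the group algebra and $\cM=L(F)$;
\item[(S)] $R=\CC\langle X\rangle$ is the free algebra, $X$ is realized as a standard free semicircular system, and $\cM=W^*(X)$.
\end{itemize}
For $p\in R\setminus\CC$ let $C$ be the centralizer of $p$ in $R$. In case (S), Bergman's theorem \cite{B} says that $C$ is a polynomial ring in one variable. In case (G), $C$ is the coordinate ring of a nonsingular curve \cite{Mi}, and according to the recent preprint \cite{MM} it is a polynomial or Laurent polynomial ring.

\medskip

\noindent The corresponding problem in $\cM$ is to find, for self-adjoint $p$, the commutant of $p$ and the amenable von Neumann subalgebras containing $p$. It has been solved for special elements. Popa \cite{Po} proved that a free generator of $F$ generates a maximal amenable subalgebra. The radial element $\sum_{x\in X}(x+x^{-1})$ generates a maximal abelian subalgebra by Pytlik \cite{Py}, and a maximal amenable one by Cameron, Fang, Ravichandran and White \cite{CFRW}. Fig\`a-Talamanca and Steger \cite{FS} decomposed the regular representation into irreducibles along weighted versions of this element. Boutonnet and Popa \cite{BP} proved maximal amenability for weighted sums of semicircular elements taken from the factors of a free product.

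\medskip

\noindent These arguments, however, depend on the particular form of the element. The solution of the Peterson--Thom conjecture \cite{Ha, BeC, BoC} shows that $p$ lies in a unique maximal amenable subalgebra, but does not identify that subalgebra. To our knowledge it was not known whether the commutant of $p$ is always abelian, and maximal amenability was open even for $\sum t_x(x+x^{-1})$ with unequal positive weights.

\medskip

\noindent Here we solve the problem for every $p$.

\begin{theorem}\label{main}
In either case {\rm (G)} or {\rm (S)}, let $p\in R$ be self-adjoint and not a scalar, and let $A=W^*(C)$. Then $A$ is abelian, $A=\{p\}'\cap\cM$, and every amenable von Neumann subalgebra of $\cM$ containing $p$ is contained in $A$. In particular, $A$ is maximal abelian and maximal amenable in $\cM$.
\end{theorem}

\noindent Thus two noncommuting self-adjoint elements of $R$ never generate an amenable algebra. In case (S), Bergman's theorem now shows that $W^*(p)$ itself is maximal amenable whenever $p$ is not a polynomial of degree at least two in another element of $R$.

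\medskip

\noindent The starting point is the device of Li and Yu \cite{LY} for estimating degrees in two-generated subalgebras. One conjugates $p$ into a series in a single monomial $h$, removes from a second element the part that is a series in $h$, and follows the leading monomial of the rest. We use it to determine all eigenvectors of $p$ in the modules $R/(\lambda-p)R$ for generic $\lambda$. We then show that these modules control both the commutant of $p$ and the states centralized by $p$.

\medskip

\noindent Several other ideas are borrowed. Central states were brought to maximal amenability by Boutonnet and Carderi \cite{BC}. Finite rank commutators with half-tree projections appear in \cite{Li, DR}, and boundary representations of $F$ in \cite{FS, KS}. Lemma \ref{fibres}(ii) is close to Vol\v ci\v c's free Bertini theorem \cite{Vo}, and Lemma \ref{cores} adapts known facts on Leavitt and Cuntz algebras \cite{AB, DKS}. We prove the versions that we need.

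\section{Proof of the main result}

\noindent We treat case (G), and list the changes for case (S) at the end of the proof. Let $\tau$ be the trace of $\cM$. We regard $\cM$ as a subspace of $\ell^2(F)$, on which it acts from the left, and write $\rho(f)$ for right multiplication by $f$. Fix a countable field $K\subset\CC$ containing the coefficients of $p$. If $C_K$ is the centralizer of $p$ in $KF$, then $C=\CC\otimes_KC_K$.

\medskip

\noindent We quote the following two facts.
\begin{itemize}
\item[(a)] Over any field, free algebras and free group algebras are free ideal rings. In particular they are domains, every right ideal is free of unique rank, and the principal right ideals containing a given nonzero element form a sublattice of finite length in the lattice of right ideals \cite{Co, Le}.
\item[(b)] The spectral distribution $\nu$ of $p$ with respect to $\tau$ has no atoms, and its Cauchy transform is algebraic. See \cite{Li, Sa} for (G) and \cite{SS} for (S).
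\end{itemize}
An algebraic Cauchy transform has finite boundary values outside a finite set, so $\nu$ is absolutely continuous. Since $\tau$ is faithful, $p$ and $\rho(p)$ have purely absolutely continuous spectrum on $\ell^2(F)$.

\medskip

\noindent Give $F$ a total order invariant on both sides. Let $K((F))$ be the Malcev--Neumann skew field of series with reverse well-ordered support, and let $v(y)$ be the greatest element in the support of $y\neq0$. Reversing the order if necessary, we have $v(p)\neq1$. The centralizer of $v(p)$ in $F$ is then a maximal cyclic subgroup $\langle h\rangle$. The next lemma is Bergman's \cite{B1}; its proof is also given in \cite{LY}.

\begin{lemma}[\textbf{on centralizers}]\label{bergman}
There is $e\in K((F))$ with leading term $1$ such that $e^{-1}pe$ has leading monomial $v(p)$ and support in $\langle h\rangle$.
\end{lemma}

\begin{lemma}[\textbf{on leading monomials}]\label{leading}
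The algebra $C_K$ is commutative. If $y\in KF\setminus C_K$, then the elements $p^iyp^j$, $i,j\geq0$, are linearly independent modulo $C_K$.
\end{lemma}

\begin{proof}
Put $\tilde p=e^{-1}pe$. For $y\in KF$ write $e^{-1}ye=y_0+r$, where $y_0$ is supported in $\langle h\rangle$ and $r$ is supported outside it. If $r=0$, then $y\in C_K$.

Suppose $r\neq0$. Maximal cyclic subgroups of $F$ are malnormal, so the leading monomials $v(p)^iv(r)v(p)^j$ of the series $\tilde p^{\,i}r\tilde p^{\,j}$ are pairwise distinct. Hence every nontrivial linear combination of these series is nonzero. It is supported outside $\langle h\rangle$, whereas the series $\tilde p^{\,i}y_0\tilde p^{\,j}$ are supported inside. So no nontrivial combination of the $p^iyp^j$ lies in the commutative field $eK((\langle h\rangle))e^{-1}$. In particular $py\neq yp$. Thus $C_K$ is the intersection of $KF$ with this field, and both claims follow.
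\end{proof}

\noindent For $\lambda\in\CC$ let $N_\lambda=R/(\lambda-p)R$. An element $\eta$ of a right $R$-module is a \emph{$\mu$-eigenvector} if $\eta p=\mu\eta$. The class of $1$ is a $\lambda$-eigenvector generating $N_\lambda$.

\begin{lemma}[\textbf{on generic fibres}]\label{fibres}
Let $\lambda$ be transcendental over $K$.

{\rm (i)} Every nonzero eigenvector in $N_\lambda$ lies in the image of $C$ and has eigenvalue $\lambda$. Every $R$-endomorphism of $N_\lambda$ is left multiplication by an element of $C$.

{\rm (ii)} If $I$ is a principal right ideal containing $\lambda-p$, then $I/(\lambda-p)R$ is a direct summand of $N_\lambda$.
\end{lemma}

\begin{proof}
(i) Let $s$ and $t$ act on $Y=KF/C_K$ by left and right multiplication by $p$. By Lemma \ref{leading}, $Y$ is a torsion-free $K[s,t]$-module, so its finitely generated submodules embed in free modules. The map $s\mapsto\lambda$ makes $\CC$ flat over $K[s]$. Hence
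$$\CC\otimes_{K[s]}Y=R/(C+(\lambda-p)R)$$
is torsion-free over $\CC[t]$, and every eigenvector in $N_\lambda$ comes from some $c\in C$. Its eigenvalue is $\lambda$, because $cp=pc$ and $\lambda c$ have the same class. For an endomorphism, apply this to the image of $1$.

(ii) Consider the lattice of principal right ideals containing the nonunit $\lambda-p$. By (a) it is modular of finite length. Such a lattice is complemented if its least element is the meet of its coatoms. So it suffices to show that the intersection $J$ of the coatoms is $(\lambda-p)R$.

The proper principal right ideal $J$ is stable under $\mathrm{Aut}(\CC/K(\lambda))$ acting on coefficients. The fixed field of this group is $K(\lambda)$, so $J=\CC\otimes_{K(\lambda)}J_0$ for a right ideal $J_0$ of $K(\lambda)F$. By (a), $J_0$ is free of rank one. Thus $J=dR$ and $\lambda-p=dd'$ with $d,d'\in K(\lambda)F$.

The group algebra of $F$ over each residue field of $K[\lambda]$ is a domain, so Gauss's lemma lets us rescale $d,d'$ to lie in $(KF)[\lambda]$. One of them has degree zero in $\lambda$, and comparing coefficients of $\lambda$ shows that it is a unit. Since $J\neq R$, this factor is $d'$.
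\end{proof}

\noindent Next we bring in the tree structure of $F$. Let $\Sigma=X\cup X^{-1}$. For a reduced word $u$ and a function $f$ on $F$ put
$$(V_uf)(g)=\begin{cases}f(gu)&\text{if the product $gu$ has no cancellation,}\\0&\text{otherwise.}\end{cases}$$
The product $V_{s_1}\cdots V_{s_m}$, $s_i\in\Sigma$, equals $V_{s_1\cdots s_m}$ if this word is reduced, and is zero otherwise. The matrices $V_s$ and $V_s^*$ act on $R$, on $\ell^2(F)$, and on the space $\CC^F$ of all functions. We have $\rho(s)=V_s^*+V_{s^{-1}}$, and $P_s=V_s^*V_s$ is the projection onto the words ending in $s$. On $\CC^F/R$,
\begin{equation}\label{rel}
V_sV_t^*=\delta_{st}(1-P_{s^{-1}}),\qquad \sum_{s\in\Sigma}P_s=1.
\end{equation}

Let $\cL$ be the abstract unital $*$-algebra with generators $V_s$ and relations \eqref{rel}. Let $\cP$ be the unital subalgebra generated by the $V_s$ alone. The relations give $V_sV_s^*V_s=V_s$ and $V_{s^{-1}}V_s=0$. Hence every left $\cL$-module is a right $R$-module by $\eta s=(V_s^*+V_{s^{-1}})\eta$. They also show that $\cL$ is spanned by the products $V_u^*V_w$, and that
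\begin{equation}\label{part}
\sum_{|u|=m}V_u^*V_u=1,\qquad V_wV_u^*\in\cP\quad\text{if }|w|>|u|.
\end{equation}

A finite-dimensional $\cP$-submodule $S$ of an $\cL$-module $N$ \emph{absorbs} $N$ if, for each $\eta\in N$, we have $V_u\eta\in S$ for all sufficiently long $u$. If such an $S$ exists, $N$ has \emph{finite type}. This property passes to submodules and quotients. By \eqref{part}, every finite-dimensional $\cP$-submodule $S$ absorbs $\cL S$. A \emph{core} is a finite-dimensional simple $\cP$-module on which some $V_s$ is nonzero. By \eqref{part} again, every finite-dimensional simple $\cP$-submodule of an $\cL$-module is a core.

\begin{lemma}[\textbf{on cores}]\label{cores}
{\rm (i)} A simple $\cL$-module $N$ of finite type contains a core $S$. Every core which is a subquotient of $N$ is isomorphic to $S$, and $S$ determines $N$ up to isomorphism.

{\rm (ii)} Let $S,S'$ be finite-dimensional $\cP$-submodules in a $*$-representation of $\cL$ on a Hilbert space. If $0\neq S'\subset\overline{\cL S}$, then $S\cap S'\neq0$.
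\end{lemma}

\begin{proof}
(i) An absorbing subspace of $N$ is nonzero by \eqref{part}, so it contains a core $S$. Then $N=\cL S$, and each vector of $N/S$ is killed by all long $V_u$. A core $S'$ satisfies $S'=\sum_{|u|=m}V_uS'$ for all $m$, so it cannot be a subquotient of $N/S$.

Let $N'$ be another such module with an isomorphic core, and let $\Gamma\subset N\oplus N'$ be the graph of an isomorphism of the cores. If $(\eta,0)\in\cL\Gamma$, then $(V_u\eta,0)\in\Gamma$ for all long $u$. Hence these $V_u\eta$ vanish, and $\eta=0$. The same holds for the other coordinate, so $\cL\Gamma$ is the graph of an isomorphism $N\to N'$.

(ii) If $S\cap S'=0$, there is $c>0$ with $\operatorname{dist}(\zeta,S)\geq c\|\zeta\|$ for $\zeta\in S'$. Take $0\neq\eta\in S'$. For any $\eta'\in\cL S$ and large $m$,
$$c^2\|\eta\|^2\leq\sum_{|u|=m}\operatorname{dist}(V_u\eta,S)^2\leq\sum_{|u|=m}\|V_u(\eta-\eta')\|^2=\|\eta-\eta'\|^2 .$$
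This contradicts $\eta\in\overline{\cL S}$.
\end{proof}

\begin{lemma}[\textbf{on ranks}]\label{ranks}
Let $I$ be a right ideal of $R$. If the $R$-module $N=R/I$ comes from an $\cL$-module of finite type, then $I$ is principal.
\end{lemma}

\begin{proof}
Let $\CC$ be the trivial module. The augmentation ideal is free on the elements $x-1$, so $\operatorname{Tor}^R_1(N,\CC)$ and $N\otimes_R\CC$ are the kernel and cokernel of
$$\partial:N^X\to N,\qquad(\zeta_x)\mapsto\sum_x\zeta_x(x-1).$$
Since $V_x$ maps $P_xN$ bijectively onto $(1-P_{x^{-1}})N$, the formula $\zeta_x=V_x\eta-P_{x^{-1}}\eta$ defines a bijection $N\to N^X$. We have
$$\zeta_x(x-1)=(P_x+P_{x^{-1}}-V_x-V_{x^{-1}})\eta,$$
so this bijection turns $\partial$ into $1-\sum_sV_s$. If $S$ absorbs $N$, then $\sum_sV_s$ is locally nilpotent on $N/S$. The kernel and cokernel can therefore be computed on $S$, and have the same finite dimension. The exact sequence
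$$0\to\operatorname{Tor}^R_1(N,\CC)\to I\otimes_R\CC\to\CC\to N\otimes_R\CC\to0$$
shows that the free module $I$ has rank one.
\end{proof}

\noindent The resolvent $G_z=(z-p)^{-1}$ provides such structures on $N_\lambda$. Call a real number $\lambda$ \emph{good} if it is transcendental over $K$ and the finite limits
$$G_{\lambda\pm i0}(g)=\lim_{\eps\downarrow0}G_{\lambda\pm i\eps}(g)$$
exist for all $g\in F$. Each $G_z(g)$ is the Cauchy transform of a complex measure, so almost every $\lambda$ is good.

Let $W$ be one of the operators $V_s,V_s^*$. We have $V_s=\rho(s^{-1})P_s$, and left multiplication by a fixed group element does not change the last letter of a long word. So the matrix $[W,p]$ has finitely many nonzero entries. For $x\in R$ and nonreal $z$, applying $z-p$ shows that
\begin{equation}\label{green}
W(G_zx)=G_z(W^zx),\qquad\text{where } W^zx=Wx+[W,p](G_zx)\in R.
\end{equation}
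As $z$ varies, $W^zx$ stays in a finite-dimensional space and depends on finitely many values of $G_z$. Hence \eqref{green} passes to the limit $z=\lambda\pm i0$ for good $\lambda$.

Let $\Phi\subset R$ be the span of a ball in $F$ about $1$, large enough to contain the ranges of all the $[W,p]$. Then $\Phi$ is invariant under the $V_s^z$, and each $x\in R$ is sent into $\Phi$ by all sufficiently long products of them.

For $z=\lambda\pm i0$ we have $(\lambda-p)G_z=G_z(\lambda-p)=1$. Thus $x\mapsto G_zx$ is injective and induces an isomorphism of $R$-modules
$$N_\lambda\cong G_zR/R\subset\CC^F/R.$$
By \eqref{green} the image is an $\cL$-submodule, and the image of $\Phi$ absorbs it. We write $N_\lambda^\pm$ for $N_\lambda$ with these two $\cL$-module structures.

\begin{proposition}\label{semisimple}
For good $\lambda$, each of $N_\lambda^\pm$ is a finite direct sum of simple $\cL$-modules of finite type. If $\lambda\neq\mu$ are good, then $N_\lambda^+\oplus N_\lambda^-$ and $N_\mu^+\oplus N_\mu^-$ have no core as a common subquotient.
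\end{proposition}

\begin{proof}
By Lemmas \ref{ranks} and \ref{fibres}, any $\cL$-submodule of $N_\lambda^\pm$ is the image of an idempotent $R$-endomorphism, and this is left multiplication by some $c\in C$. Now $cG_z=G_zc$, and $[W,c]$ maps $\CC^F$ into $R$. So the idempotent is $\cL$-linear. Hence the cyclic module $N_\lambda^\pm$ is semisimple.

By Lemma \ref{cores}(i), a common core would give a common simple summand. A simple summand of $N_\mu^\pm$ contains a nonzero $\mu$-eigenvector, namely the component of $1$. By Lemma \ref{fibres}(i), $N_\lambda$ contains none.
\end{proof}

\begin{proposition}\label{commutant}
$\{p\}'\cap\cM=A$.
\end{proposition}

\begin{proof}
For good $\lambda$, $z=\lambda+i\eps$ and $x,y\in R$, put
$$\langle x,y\rangle_\lambda=\lim_{\eps\downarrow0}\frac{\eps}{\pi}\langle G_zx,G_zy\rangle .$$
The limit exists because $2i\eps G_z^*G_z=G_{\bar z}-G_z$. The expression under the limit is the Poisson integral of the spectral measure of $p$ at $(x,y)$, so the limit is the density of that measure. Let $H_\lambda$ be the Hausdorff completion of $R$ for this form, and let $D_\lambda$ be the image of $R$ in it. By absolute continuity,
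$$\ell^2(F)=\int^\oplus H_\lambda\,d\lambda,$$
with $p$ acting as multiplication by $\lambda$.

The vectors $G_z(\lambda-p)x=x-i\eps G_zx$ are bounded, so $D_\lambda$ is a quotient of $N_\lambda$. By \eqref{green},
\begin{equation}\label{form}
\langle W^{\lambda+i0}x,y\rangle_\lambda=\lim_{\eps\downarrow0}\frac{\eps}{\pi}\langle WG_zx,G_zy\rangle .
\end{equation}
Hence $W^{\lambda+i0}$ induces a contraction of $H_\lambda$, with adjoint $(W^*)^{\lambda+i0}$. So $H_\lambda$ is a $*$-representation of $\cL$, and its dense submodule $D_\lambda$ is a quotient of $N_\lambda^+$. Let $W^+$ be the direct integral of these contractions.

Put $u_t=e^{-itp}$ and $W_\eps=2\eps\int_0^\infty e^{-2\eps t}u_t^*Wu_t\,dt$. Since $G_z=-i\int_0^\infty e^{itz}u_t\,dt$, Plancherel's theorem gives
$$\langle W_\eps x,y\rangle=\int\frac{\eps}{\pi}\langle WG_{\lambda+i\eps}x,G_{\lambda+i\eps}y\rangle\,d\lambda .$$
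The integrand is dominated by the sum of the Poisson integrals of the spectral densities of $x$ and $y$, and these converge in $L^1$. By \eqref{form}, the contractions $W_\eps$ converge weakly to $W^+$.

Let $T\in\{p\}'\cap\cM$. We claim that $\langle[T,W]u_tx,u_ty\rangle\to0$ as $t\to\infty$, for $x,y\in R$. For $T_0\in R$ in place of $T$ this holds because $[T_0,W]$ has finite rank and $u_t\to0$ weakly. The claim follows by approximation, since
$$|\langle[T-T_0,W]u_tx,u_ty\rangle|\leq2\|T-T_0\|_2\,\|x\|_{\cM}\|y\|_{\cM}.$$
As $T$ commutes with $u_t$, averaging in $t$ gives $[T,W^+]=0$. Therefore $T=\int^\oplus T_\lambda\,d\lambda$, where almost every $T_\lambda$ commutes with $\cL$.

Fix such a good $\lambda$. By Proposition \ref{semisimple}, $D_\lambda$ is a sum of simple modules $N$ of finite type. The image $S$ of $\Phi$ satisfies $\cL S=D_\lambda$. If $T_\lambda N\neq0$, then $T_\lambda N$ is simple and its core meets $S$ by Lemma \ref{cores}(ii), so $T_\lambda N\subset D_\lambda$. Thus $T_\lambda1$ is a $\lambda$-eigenvector in $D_\lambda$. The map $N_\lambda^+\to D_\lambda$ splits, so by Lemma \ref{fibres}(i) this vector lies in the image of $C$.

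This holds for almost all $\lambda$. Hence $T$, as a vector of $\ell^2(F)$, lies in the closed span of $W^*(p)C$, which is contained in $L^2(A)$. So $T\in A$. The other inclusion is clear.
\end{proof}

\noindent To handle amenable subalgebras we must consider other representations as well. Let $\cB$ be the $C^*$-algebra generated by the $V_s$ on $\ell^2(F)$. It contains $\rho(R)$. A \emph{boundary representation} is a unital representation of $\cB$ which kills the rank one projection $1-\sum_sP_s$. It is then a $*$-representation of $\cL$.

\begin{lemma}[\textbf{on cancellation}]\label{cancel}
Let $a=\sum_{|u|\leq m}c_uV_u\in\cB$. Suppose that $f=f^*\in\cM$ is annihilated by $a$ as a vector of $\ell^2(F)$. Then
$$\|a\rho(f)a^*\|\leq\kappa\Big(\sum_u|c_u|\Big)^2\max_{|g|\leq4m}|f(g)|,$$
where $\kappa$ depends only on $m$ and $|X|$.
\end{lemma}

\begin{proof}
For $g_1,g_2\in F$,
$$\langle a\rho(f)a^*\delta_{g_1},\delta_{g_2}\rangle=\sum_{u,w}\bar c_uc_w\,f(u^{-1}g_1^{-1}g_2w),$$
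where the sum is over those $u,w$ for which $g_1u$ and $g_2w$ have no cancellation. Remove the longest common prefix from $g_1$ and $g_2$. If more than $m$ letters of $g_2$ remain, then $u^{-1}g_1^{-1}g_2$ ends in the same letter as $g_2$. The sum over $w$ is then $(af)(u^{-1}g_1^{-1}g_2)=0$. The operator is self-adjoint, so the entry also vanishes if more than $m$ letters of $g_1$ remain. Hence nonzero entries have $|g_1^{-1}g_2|\leq2m$, and the Schur test gives the bound.
\end{proof}

\begin{lemma}[\textbf{on eigenvectors}]\label{eigen}
Let $\lambda$ be good, and let $\eta\neq0$ be a $\lambda$-eigenvector in a boundary representation $\sigma$. Then $\cP\eta$ is finite-dimensional. If $\sigma$ is irreducible, it has no other good eigenvalue.
\end{lemma}

\begin{proof}
Write $z=\lambda+i\eps$. We first prove the following claim. Suppose that, along a sequence $\eps\downarrow0$, the elements $a_\eps$ are combinations of a fixed finite set of operators $V_u$, with coefficients converging to those of $a$, and that $a_\eps G_z=a_\eps G_{\bar z}=0$. Then $\sigma(a)\eta=0$.

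Indeed, the element
$$f_\eps=\frac{G_{\bar z}-G_z}{2i}=\frac{\eps}{(\lambda-p)^2+\eps^2}$$
is self-adjoint and is annihilated by $a_\eps$. Its values on any ball stay bounded, because $\lambda$ is good. The eigenprojection $E$ of $\sigma(\rho(p))$ at $\lambda$ satisfies $E\leq\eps\,\sigma(\rho(f_\eps))$. By Lemma \ref{cancel},
$$\|\sigma(a_\eps)E\|^2\leq\eps\|a_\eps\rho(f_\eps)a_\eps^*\|\to0,$$
which proves the claim.

For $\eps\geq0$, let the free algebra on symbols $V_s$ act on $\Psi_\eps=\Phi\oplus\Phi$ by $V_s^z\oplus V_s^{\bar z}$. This action is continuous at $\eps=0$. By \eqref{green}, a polynomial in the $V_s$ that kills $(1,1)\in\Psi_\eps$ also kills $G_z$ and $G_{\bar z}$. Put $d=2\dim\Phi$. For any $d+1$ distinct reduced words $u$, some combination of the $V_u$ with $\sum|c_u|=1$ kills $(1,1)$. Passing to a convergent subsequence and using the claim, we get $\dim\cP\eta\leq d$.

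Let $S\subset\cP\eta$ be a core. For polynomials $b,b'$ in the $V_s$, let $\chi_\eps$ be the characteristic polynomial of $b$ on $\Psi_\eps$. By the Cayley--Hamilton theorem, the claim applies to $a_\eps=\chi_\eps(b)b'$. Hence $\chi_0(b)$ kills $\cP\eta$. If $S$ were not a composition factor of $\Psi_0$, the Chinese remainder theorem would give $b$ acting as $1$ on $S$ and as $0$ on all these factors. Then $\chi_0(b)=b^d$ would not kill $S$. So $S$ is a composition factor of $\Psi_0$.

The kernel of $\Phi\to N_\lambda^\pm$ is identified by $G_{\lambda\pm i0}$ with a finite-dimensional subspace of $R$, on which all long $V_u$ vanish. Therefore $S$ is a subquotient of $N_\lambda^+\oplus N_\lambda^-$.

Finally, let $\sigma$ be irreducible, and let $S'$ be a core obtained in the same way from a good eigenvalue $\mu$. Since $\cL S$ is dense, Lemma \ref{cores}(ii) gives $S=S'$. By Proposition \ref{semisimple}, $\mu=\lambda$.
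\end{proof}

\noindent For $b\in\cB$ put $\Theta(b)=\sum_sV_s^*bV_s$ and $\Theta_m(b)=\frac1m\sum_{j<m}\Theta^j(b)$.

\begin{lemma}[\textbf{on averages}]\label{averages}
Let $\sigma$ be a boundary representation with a cyclic eigenvector $\eta$ of good eigenvalue. Then $\sigma$ is a finite direct sum of irreducible representations. If $\sigma$ is irreducible, then $\sigma(\Theta_m(b))$ converges weakly to a scalar $\omega_\sigma(b)$ for each $b\in\cB$, and the state $\omega_\sigma$ determines $\sigma$ up to equivalence.
\end{lemma}

\begin{proof}
Let $T$ commute with $\sigma(\cB)$, and let $\zeta,\zeta'\in\cL\eta$. Then
$$\langle T\zeta,\zeta'\rangle=\sum_{|u|=m}\langle TV_u\zeta,V_u\zeta'\rangle .$$
Taking $m$ large, we see that $T$ is determined by its compression to $\cP\eta$. So the commutant is finite-dimensional, which gives the first assertion.

Let $\sigma$ be irreducible. The dense subspace $\cL\eta$ is a directed union of finite-dimensional $\cP$-submodules $S$. Compression to $S$ intertwines $\Theta$ with a unital completely positive map of $\operatorname{End}(S)$, whose Ces\`aro means converge. Hence the bounded sequence $\sigma(\Theta_m(b))$ has a weak limit $Z$, and $Z=\sum_sV_s^*ZV_s$. By \eqref{rel}, $Z$ commutes with each $P_s$, and then
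$$V_sZ=(1-P_{s^{-1}})ZV_s=ZV_s.$$
The same holds for $Z^*$, so $Z$ is a scalar.

This scalar is a positive linear functional of the compression of $\sigma(b)$ to $\cP\eta$. Thus $\omega_\sigma$ is a finite convex combination of vector states of $\sigma$, and its GNS representation is a multiple of $\sigma$.
\end{proof}

\medskip

\noindent\textbf{Proof of Theorem \ref{main}.}
The algebra $C$ is closed under $*$, so $A$ is abelian by Lemma \ref{leading}. Let $Q\subset\cM$ be amenable, that is, injective, with $p\in Q$. By Proposition \ref{commutant} it remains to show that $Q$ commutes with $p$.

By injectivity, the trace-preserving expectation $\rho(\cM)\to\rho(Q)$ extends to a conditional expectation $B(\ell^2(F))\to\rho(Q)$. Composing with the trace gives a state $\varphi$ on $B(\ell^2(F))$ which is the trace on $\rho(\cM)$ and satisfies $\varphi(yb)=\varphi(by)$ for $y\in\rho(Q)$. On compact operators, $\varphi$ is given by a positive trace class operator commuting with $\rho(p)$. This operator is zero, because $\rho(p)$ has no eigenvalues. So the GNS representation $\pi$ of $\varphi$ kills the compact operators.

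Let $\xi$ be the GNS vector and put $H=\overline{\pi(\cB)\xi}$. The formula
$$J_y\pi(b)\xi=\pi(by)\xi,\qquad y\in\rho(Q),\ b\in B(\ell^2(F)),$$
defines a $*$-antirepresentation of $\rho(Q)$ commuting with $\pi$. We have $\|\pi(\rho(f))\xi\|=\|f\|_2$ for $f\in\cM$, so $\pi(\rho(\cM))\xi\subset H$. Hence $H$ is invariant under $J$, and $J$ is faithful on $H$. We restrict $J$ and $\pi(\cB)$ to $H$, and put $\Lambda=J_{\rho(p)}$. It suffices to prove that
\begin{equation}\label{goal}
\Lambda\in\pi(\cB)'',
\end{equation}
for then $\Lambda$ commutes with every $J_y$, and so $p$ commutes with $Q$.

The operator $\Lambda$ commutes with $\pi(\cB)$, and $\Lambda\xi=\pi(\rho(p))\xi$. Its spectral measure at the $\pi(\cB)$-cyclic vector $\xi$ is $\nu$. Disintegrate the representation of the separable algebra $\cB$ over $\Lambda$:
$$\pi=\int^\oplus\pi_\lambda\,d\nu(\lambda),\qquad\xi=\int^\oplus\xi_\lambda\,d\nu(\lambda).$$
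There is a conull Borel set $\Omega$ of good numbers on which $\pi_\lambda$ is a boundary representation and $\xi_\lambda$ is a cyclic $\lambda$-eigenvector. By Lemma \ref{averages}, each such $\pi_\lambda$ is a finite sum of irreducible representations $\sigma$. The component of $\xi_\lambda$ in each of them is a nonzero $\lambda$-eigenvector. By Lemmas \ref{averages} and \ref{eigen}, the state $\omega_\sigma$ determines $\lambda$.

Let $(b_j)$ be a dense sequence in the self-adjoint part of the unit ball of $\cB$. By dominated convergence, $\pi(\Theta_m(b_j))$ converges weakly to an operator $Z_j\in\pi(\cB)''$, which acts on each summand $\sigma$ of $\pi_\lambda$ as the scalar $\omega_\sigma(b_j)$. The $Z_j$ commute with one another, with $\Lambda$, and with $\pi(\cB)$. The joint spectral measure of $((Z_j),\Lambda)$ at $\xi$ has the form
$$\int\beta_\lambda\otimes\delta_\lambda\,d\nu(\lambda),$$
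where $\beta_\lambda$ is carried by the finitely many points $(\omega_\sigma(b_j))_j\in[-1,1]^{\mathbb N}$ with $\sigma\subset\pi_\lambda$.

After shrinking $\Omega$, the map $\lambda\mapsto\beta_\lambda$ is Borel. The set
$$\{(w,\lambda):\lambda\in\Omega,\ \beta_\lambda(\{w\})>0\}$$
is then Borel and conull, and the projection to $w$ is injective on it. By the Lusin--Suslin theorem, $\lambda=\psi(w)$ on this set for a bounded Borel function $\psi$. Hence $\Lambda\xi=\psi((Z_j))\xi$. Both operators commute with $\pi(\cB)$, so they are equal. This proves \eqref{goal}, and the theorem in case (G).

\medskip

\noindent In case (S), replace $\ell^2(F)$ by the full Fock space $L^2(\cM)=\ell^2(X^*)$, where $X^*$ is the free monoid. Then $R$ is again the space of finitely supported functions. Lemma \ref{leading} applies to $K\langle X\rangle\subset KF$, and Lemma \ref{fibres} has the same proof. Take $\Sigma=X$, regard all words as reduced, and put $(V_uf)(g)=f(gu)$. Now $\rho(s)=V_s+V_s^*$, and the first relation in \eqref{rel} becomes $V_sV_t^*=\delta_{st}$. Formula \eqref{part} is unchanged, and the factor $1-P_{s^{-1}}$ in Lemma \ref{averages} becomes $1$. Only three other computations used the group structure.

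First, the matrices $[W,y]$, $y\in R$, still have finitely many nonzero entries. This is because left and right creation and annihilation operators commute up to multiples of the vacuum projection.

Second, in Lemma \ref{ranks} we use the augmentation $x\mapsto0$, so that $\partial(\zeta_x)=\sum\zeta_xx$. The bijection $\eta\mapsto(V_x\eta)_x$ turns $\partial$ into $1+\sum_xV_x^2$, and $\sum_xV_x^2$ is locally nilpotent on $N/S$.

Third, let $\tilde g$ denote the reversal of a word $g$, so that $f^*(g)=\overline{f(\tilde g)}$. By the Wick product formula, the matrix entry in Lemma \ref{cancel} is
$$\sum_{u,w}\bar c_uc_w\sum_{g_1u=kr,\ g_2w=kr'}f(\tilde rr').$$
The terms with $|k|\leq|g_2|$ cancel on summing over $w$, since $af=0$. Among the others, those with $|k|\leq|g_1|$ cancel on summing over $u$, since $f=f^*$. In each remaining term, one of $g_1,g_2$ is a prefix of the other, their lengths differ by less than $m$, and $|\tilde rr'|\leq2m$. For each $u,w$ there are at most $m$ such terms, so the Schur test gives the same bound.

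The rest of the proof is unchanged. \qed

\begin{example}
Let $p=\sum_{s\in\Sigma}t_ss\in\CC F$, where $t_{s^{-1}}=\bar t_s\neq0$. Let $c\in C$, and let $m\geq1$ be the greatest length in its support. Comparing the coefficients of a reduced word $s_0\cdots s_m$ in $pc=cp$ gives
$$t_{s_0}\,c(s_1\cdots s_m)=c(s_0\cdots s_{m-1})\,t_{s_m}.$$
As $|X|\geq2$, any two reduced words of length $m$ are factors of one reduced word. So $c(s_1\cdots s_m)/(t_{s_1}\cdots t_{s_m})$ is constant, and subtracting a multiple of $p^m$ lowers $m$. Hence $C=\CC[p]$, and $W^*(p)$ is maximal amenable for all nonzero weights. Equal weights give the theorem of \cite{CFRW}.

For $p=x+x^{-1}$ with $x\in X$ we get $A=W^*(x)$, which gives Popa's theorem. Here $A\neq W^*(p)$, so $C$ cannot be replaced by $\CC[p]$ in Theorem \ref{main}.
\end{example}

\begin{remark}
The theorem does not extend to all virtually free groups. If $a,b$ are the two generating involutions of $\mathbb Z/2*\mathbb Z/2*\mathbb Z$, then $ab+ba$ lies in the nonabelian amenable algebra $W^*(a,b)$. For closed orientable surface groups of genus at least two, Lemmas \ref{bergman} and \ref{leading} remain true, but the finite rank commutators behind \eqref{green} are not available. We do not know whether the theorem holds for these groups.
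\end{remark}

\end{document}
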